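\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsthm,enumitem}

\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\gen}[1]{\langle #1\rangle}

\title[Ascending chains in free-by-cyclic groups]{Ascending chains and subgroup separability in free-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which free-by-cyclic groups satisfy the ascending chain condition for subgroups of bounded rank, and which are subgroup separable. The first property holds exactly when the group is virtually assembled from $3$-manifold groups along abelian subgroups. The second holds exactly when it is virtually a product or a hyperbolic $3$-manifold group. In particular, no hyperbolic free-by-cyclic group has either property. For hyperbolic groups that are virtually free-by-cyclic with kernel of arbitrary rank, both properties are equivalent to local quasiconvexity.
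\end{abstract}
\maketitle

\section{Introduction}

A group satisfies \emph{$\omega$ACC} if it has no infinite strictly ascending chain of subgroups of bounded rank. It is \emph{subgroup separable}, or \emph{LERF}, if every finitely generated subgroup is an intersection of finite index subgroups. One configuration rules out both properties.

\begin{definition}
A finitely generated subgroup $B\le G$ is \emph{properly self-conjugate} if $uBu^{-1}\subsetneq B$ for some $u\in G$.
\end{definition}

In this case $\gen{B,u}$ is a strictly ascending HNN extension. The chain $u^{-n}Bu^n$ violates $\omega$ACC, and no finite quotient distinguishes $B$ from $uBu^{-1}$.

Free groups satisfy $\omega$ACC \cite{Tak,Hig}, as do limit groups \cite{Shu}. Following work on chains of free subgroups \cite{BL,KoL}, Bering, Heikamp, Kohav, Lazarovich and Munro \cite{BHKLM} established $\omega$ACC for compact $3$-manifold groups and for torsion-free locally quasiconvex hyperbolic groups. They also showed that it passes to suitable acylindrical graphs of groups with abelian edge groups.

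How far does $\omega$ACC extend beyond these classes? The natural test case is that of \emph{free-by-cyclic} groups $F\rtimes\Z$, with $F$ a nontrivial finitely generated free group, since their theory is modeled on that of fibered $3$-manifolds. The same question arises for subgroup separability, which holds for hyperbolic $3$-manifold groups \cite{Agol,Wise}. Burns, Karrass and Solitar \cite{BKS} found a free-by-cyclic group that is not LERF, and Leary, Niblo and Wise \cite{LNW} found hyperbolic examples. Kudlinska \cite{Kud} settled the case of polynomially growing monodromy. To our knowledge, it was open whether a hyperbolic free-by-cyclic group can have either property. We answer both questions for all free-by-cyclic groups.

\begin{theoremA}\label{thmA}
Every hyperbolic free-by-cyclic group has a properly self-conjugate subgroup. Hence it is not LERF and does not satisfy $\omega$ACC. If the monodromy is fully irreducible, then the group is virtually a strictly ascending HNN extension of a finitely generated group.
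\end{theoremA}

A \emph{piece} is either a product $F'\times\Z$ with $F'$ finitely generated free, or the fundamental group of a complete finite-volume hyperbolic $3$-manifold. Let $\HH_0$ be the class of pieces. Let $\HH_{d+1}$ consist of the fundamental groups of finite acylindrical graphs of groups with abelian edge groups and vertex groups in $\HH_d$. Put $\HH=\bigcup_d\HH_d$.

\begin{theoremA}\label{thmB}
For a free-by-cyclic group $G$ the following are equivalent.
\begin{enumerate}
\item $G$ satisfies $\omega$ACC.
\item $G$ has no properly self-conjugate subgroup.
\item A finite index subgroup of $G$ belongs to $\HH$.
\end{enumerate}
\end{theoremA}

\begin{theoremA}\label{thmC}
A free-by-cyclic group is LERF if and only if it is virtually a piece.
\end{theoremA}

Thus the free-by-cyclic groups with $\omega$ACC are exactly those reached by iterating the theorems of \cite{BHKLM}. The theorem on locally quasiconvex groups has a converse as well.

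\begin{theoremA}\label{thmD}
Let $G$ be a hyperbolic group that is virtually $F\rtimes\Z$, where $F$ is free of arbitrary rank. The following are equivalent.
\begin{enumerate}
\item $G$ satisfies $\omega$ACC.
\item $G$ is LERF.
\item $G$ has no properly self-conjugate subgroup.
\item $G$ is locally quasiconvex.
\end{enumerate}
\end{theoremA}

By Kielak and Linton \cite{KL}, Theorem~\ref{thmD} covers every virtually compact special hyperbolic group of cohomological dimension two with vanishing second $L^2$-Betti number. By the recent preprint \cite{OAI}, it covers every hyperbolic one-relator group.

To prove Theorem~\ref{thmA} we compare the suspension semiflows of the monodromy and of its inverse. For a $3$-manifold these are one flow run in two directions. In a hyperbolic free-by-cyclic group, we find an element that is a closed orbit of only one of them (Section~\ref{sec:two}). In a finite cover we then tilt the fibration class towards this orbit, keeping it positive along the other semiflow (Section~\ref{sec:hyp}). This produces a class that lies in the Bieri--Neumann--Strebel invariant while its negative does not. The general case reduces to the hyperbolic one by Dehn filling (Section~\ref{sec:gen}).

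Several ideas come from earlier work. Asymmetry of the invariant was used to disprove separability in \cite{LNW}. The two lemmas of Section~\ref{sec:bns} adapt results of Dowdall, Kapovich and Leininger \cite{DKL}, which are modeled on those of Fried \cite{Fri}. Liu \cite{Liu} used virtual specialness to isolate orbits of pseudo-Anosov flows in the homology of finite covers. The underlying difference between an automorphism and its inverse is due to Handel--Mosher \cite{HM1} and Guirardel \cite{Gui}.

\section{Preliminaries}

Throughout, $G=F\rtimes\gen t$ is free-by-cyclic unless stated otherwise, and $\chi\colon G\to\Z$ is the projection. We write $G(k)=\chi^{-1}(k\Z)$. When we replace $G$ by $G(k)$, we replace $\chi$ by $\chi/k$.

\subsection{The Bieri--Neumann--Strebel invariant}

For a finitely generated group $L$, let $\Sigma(L)$ be the set of nonzero homomorphisms $\xi\colon L\to\R$ such that $\{\xi\ge0\}$ spans a connected subgraph of a Cayley graph. We use three standard facts \cite{BNS,Str}.

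\begin{enumerate}[label=($\Sigma$\arabic*)]
\item\label{S1} If $\xi$ has cyclic image, $\xi\in\Sigma(L)$ and $-\xi\notin\Sigma(L)$, then $L$ is a strictly ascending HNN extension of a finitely generated group.
\item\label{S2} If $\pi\colon L\to Q$ is onto and $\xi\circ\pi\in\Sigma(L)$, then $\xi\in\Sigma(Q)$.
\item\label{S3} Let $L$ act cocompactly on a connected graph $Y$, with finitely generated vertex stabilizers on which $\xi\ne0$ vanishes. Let $h\colon Y\to\R$ be a \emph{height function}: it is linear on edges, and $h(uy)=h(y)+\xi(u)$. Then $\xi\in\Sigma(L)$ if and only if there is $C$ such that, for all $r$, any two vertices of height at least $r$ are joined by a path of height at least $r-C$.
\end{enumerate}
The last fact is usually stated for Cayley graphs. A path in $Y$ lifts to a Cayley graph once we insert paths in cosets of vertex stabilizers. As $\xi$ is constant on these cosets, the general case follows.

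\subsection{Flows}

It is convenient to record a train track map by its suspension.

\begin{definition}[Flow]
A \emph{flow} for $(G,\chi)$ consists of:
\begin{itemize}
\item a disjoint union $\T=\bigsqcup_{n\in\Z}T_n$ of metric simplicial trees, with an isometric $G$-action that has finitely many orbits of edges and trivial edge stabilizers, and satisfies $gT_n=T_{n+\chi(g)}$;
\item a continuous $G$-equivariant map $\psi\colon\T\to\T$ that takes $T_n$ into $T_{n+1}$ and vertices to vertices.
\end{itemize}
We require that for some $\lambda>1$, every $\psi^n$ maps each edge onto a geodesic and multiplies distances on it by $\lambda^n$. The flow is \emph{free} if the action is free.
\end{definition}

Vertex stabilizers are free factors of $F$, so they are finitely generated. An expanding irreducible train track map \cite{BH} representing $a\mapsto t^{-1}at$ gives a free flow. Here $T_0$ is the universal cover with the Perron--Frobenius metric, $\T=G\times_FT_0$, and $t^{-1}\psi|_{T_0}$ is the lifted map. A train track map relative to a free factor system gives a flow whose nontrivial vertex stabilizers are the groups of that system. A train track map for the inverse automorphism gives a flow for $(G,-\chi)$.

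\begin{definition}[Closed elements]
An element $g$ with $\chi(g)>0$ is \emph{closed} for $\psi$ if
\[
\psi^{k\chi(g)}(y)=g^ky\quad\text{for some } k\ge1 \text{ and } y\in\T .
\]
Then $y$ lies on a $g^k$-invariant bi-infinite orbit of $\psi$, called a \emph{closed orbit} of $g$. We call $g$ \emph{singular} if $y$ can be chosen to be a vertex. We declare $g^{-1}$ closed, or singular, whenever $g$ is. Two elements belong to the same \emph{class} if they have conjugate nonzero powers.
\end{definition}

For a free flow, the point $y$ determines $g$ up to common powers. In particular there are only finitely many singular classes.

\begin{observation}\label{obs}
Let $G$ be hyperbolic. Fix finitely many free flows of $G$, or of subgroups $F^*\rtimes\gen{t^*}$ with $F^*\le F$ finitely generated and $t^*\notin F$. Map their forests equivariantly to a Cayley graph of $G$. All orbits become uniform quasigeodesics, because $\chi$ is Lipschitz and changes at a constant nonzero rate along them. By the Morse lemma, any two closed orbits of the same element are uniformly close, level by level.
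\end{observation}

\subsection{Train tracks without Nielsen paths}

\begin{theorem}\label{age}
Suppose the monodromy of $G$ is fully irreducible and has no periodic nontrivial conjugacy class. After replacing $G$ by some $G(k)$, and possibly $\chi$ by $-\chi$, there are free flows $\theta_+$ for $\chi$ and $\theta_-$ for $-\chi$ with the following properties.
\begin{enumerate}
\item The points on closed orbits of $\theta_-$ are dense.
\item Let $\lambda$ be the stretch factor of $\theta_+$. For every $R$ there is $n_0$ such that, if $z,z'$ lie in one tree and $d(z,z')\le R$, then
\[
d(\theta_+^nz,\theta_+^nz')=\lambda^{n-n_0}\,d(\theta_+^{n_0}z,\theta_+^{n_0}z')\quad\text{for all }n\ge n_0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The monodromy is not induced by a surface homeomorphism, so its attracting and repelling trees are not both geometric \cite{HM1,Gui}. If the attracting tree is not geometric, then some power has a train track representative without periodic Nielsen paths; see \cite{BF} and \cite[\S2]{HM1}. We take $\theta_+$ from this representative, and $\theta_-$ from any train track representative of its inverse.

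By irreducibility, every interval in an edge $e$ has a $\theta_-$-iterate covering a translate of $e$. This gives (1).

For (2), recall that in the absence of periodic Nielsen paths every edge path has an iterate that tightens to a legal or trivial path \cite[Lemma 4.2.6]{BFH}. There are finitely many orbits of edge paths of a given length, so one $n_0$ works for all paths between the four endpoints of edges containing $z$ and $z'$. The geodesic $[\theta_+^{n_0}z,\theta_+^{n_0}z']$ lies in the convex hull of the images of these endpoints. Hence it lies on a geodesic between two of those images, and so it is legal.
\end{proof}

\section{Closed orbits and the invariant}\label{sec:bns}

Let $\psi$ be a flow for $(G,\chi)$. Let $Y$ be the connected graph obtained from $\T$ by joining each vertex $v$ to $\psi(v)$. Let $G'\le G$ have finite index, and let $\xi\colon G'\to\R$ vanish on vertex stabilizers. Any two height functions for $\xi$ differ by a bounded amount. We say that $\xi$ \emph{increases along} $\psi$ if there are $\varepsilon,C>0$ with
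\[
h(\psi^ny)\ge h(y)+\varepsilon n-C\qquad\text{for all }y\in\T,\ n\ge0 .
\]

\begin{lemma}\label{in}
If $\xi$ increases along $\psi$, then $\xi\in\Sigma(G')$.
\end{lemma}

\begin{proof}
Let $v,w$ be vertices of height at least $r$, joined by a path $p$ in $Y$. For large $n$ the path $\psi^n(p)$ has height at least $r$. The orbits from $v$ and $w$ to its endpoints have height at least $r-C$. Apply \ref{S3}.
\end{proof}

\begin{lemma}\label{out}
Let $\psi$ be free, let $\eta\colon G'\to\Z$ be a homomorphism, and put $\xi_s=\chi-s\eta$. Suppose that for some $s_1>0$:
\begin{enumerate}
\item $\xi_{s_1}$ vanishes on a closed element $g\in G'$;
\item the $\xi_{s_1}$-height tends to $+\infty$ along the forward orbit of every vertex.
\end{enumerate}
Then there is a rational $s\in(0,s_1]$ such that $\xi_s$ is nonzero and $\xi_s\notin\Sigma(G')$.
\end{lemma}

\begin{proof}
Call an edge $e'$ of $\T$ a \emph{child} of $e$ if $e'\subset\psi(e)$. Dividing this relation by $G'$ gives a finite directed graph $D$. Weight each arrow by the difference of the $\xi_s$-heights of the two midpoints. A directed cycle of length $n$ lifts to a line of descent from an edge $e$ to a translate $ue$, and its weight is $\xi_s(u)=n-s\eta(u)$.

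By (2), the closed orbit of $g$ contains no vertex. It therefore defines a cycle of $D$, whose weight is zero at $s_1$. Let $s\in(0,s_1]$ be the least parameter at which some simple cycle has weight zero. Then $s$ is rational, and all cycles have nonnegative weight at $s$. Let $h$ be a height function for $\xi_s$. It can drop by only a bounded amount along any line of descent. By convexity, (2) also holds for $\xi_s$, and in particular $\xi_s\neq0$.

Lift a cycle of weight zero to an infinite line of descent $e_0,e_1,\dots$. Its heights are bounded. Let $\Lambda$ be the set of edges that have some $e_i$ as a descendant. Then $h$ is bounded above on $\Lambda$.

An edge outside $\Lambda$ has no child in $\Lambda$. An edge of $\Lambda$ has exactly one, since every iterate of $\psi$ is injective on it. Consequently, the parity of the number of $\Lambda$-edges between two vertices of a tree $T_n$ is preserved by $\psi$. So the vertices of $Y$ have a $\psi$-invariant $2$-coloring in which the color changes exactly across the edges of $\Lambda$.

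The endpoints of $e_0$ have different colors, and their forward orbits reach arbitrarily large heights. Every path between these orbits crosses $\Lambda$. By \ref{S3}, $\xi_s\notin\Sigma(G')$.
\end{proof}

\section{The two flows have different closed orbits}\label{sec:two}

We first describe closed elements in a way that can be transferred between flows. Let $\psi$ be a free flow and $\chi(g)>0$. The \emph{return map} $\psi_g=g^{-1}\psi^{\chi(g)}\colon T_0\to T_0$ is a quasi-isometry, equivariant for the automorphism $a\mapsto g^{-1}ag$ of $F$.

\begin{definition}
An end of $T_0$ is \emph{attracting} for $g$ if a ray to it contains points $x_i$, tending to that end, such that the projection of $\psi_g(x_i)$ to the ray lies beyond $x_i$ by a distance tending to infinity.
\end{definition}

Suppose $F^*\le F$ is finitely generated and normalized by $g$, and that we are given a free flow, in the same direction, of a subgroup $F^*\rtimes\Z$ containing $g$. An $F^*$-equivariant map from its tree to $T_0$ is a quasi-isometric embedding that commutes with the return maps up to bounded error. Hence a point of $\partial F^*\subset\partial F$ is attracting for one flow if and only if it is attracting for the other.

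\begin{lemma}\label{ends}
Let $\psi$ be a free flow and $\chi(g)>0$.
\begin{enumerate}
\item Suppose a closed orbit of $g$ meets $T_0$ in an interior point of an interval $I$ contained in an edge. After replacing $g$ by a positive power, $\bigcup_k\psi_g^k(I)$ is a line with both ends attracting.
\item If a positive power of $g$ has two attracting ends, then $g$ is closed.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose the power so that $\psi_g$ fixes the point and both directions at it. The geodesics $\psi_g^k(I)$ are then nested, and $\psi_g$ is an expanding homothety of their union.

For (2), replace $g$ by that power. Identify the line $\ell$ between the two ends with $\R$, and let $r\colon T_0\to\ell$ be the projection. There are $a<b$ with $r\psi_g(a)<a$ and $r\psi_g(b)>b$. Let $y$ be the largest point of $[a,b]$ with $r\psi_g(y)\le y$. Then $r\psi_g(y)=y$. If $\psi_g(y)\notin\ell$, then $r\psi_g$ is constant near $y$, contradicting the choice of $y$. So $\psi_g(y)=y$.
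\end{proof}

\begin{proposition}\label{asym}
Let $G$ be hyperbolic, and let $\psi_+$ and $\psi_-$ be free flows for $\chi$ and $-\chi$. Then some element is closed and nonsingular for one of these flows and is not closed for the other.
\end{proposition}

\begin{proof}
Choose a nontrivial free factor $F^*\le F$ of least rank whose conjugacy class is periodic under the monodromy. Choose $t^*\notin F$ normalizing it, and put $G^*=F^*\rtimes\gen{t^*}$. The monodromy of $G^*$ is fully irreducible. It has no periodic nontrivial conjugacy class, as $G$ contains no $\Z^2$. After replacing $t^*$ by a power, and possibly $\chi$ by $-\chi$, Theorem~\ref{age} gives flows $\theta_\pm$ of $G^*$ running in the directions of $\psi_\pm$. In this proof, classes are taken in $G^*$.

\medskip\noindent\textbf{Step 1.} \emph{Infinitely many classes are closed for $\theta_-$ but not for $\theta_+$.}

Suppose not. Call a point \emph{good} if it lies on a closed $\theta_-$-orbit of an element that is also closed for $\theta_+$.

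The closed orbits of a single element are uniformly close to each other. They meet each edge in at most one point, since distinct points of an edge diverge. So each class accounts for finitely many points modulo $G^*$. By Theorem~\ref{age}(1), good points are dense.

Let $\kappa$ be an equivariant map from the forest of $\theta_-$ to that of $\theta_+$. It is a uniform quasi-isometry on each tree. By Observation~\ref{obs} there is $R_0$ such that, for every good point $x$, the sequence $\kappa(\theta_-^jx)$ stays $R_0$-close to a $\theta_+$-orbit run backwards.

Let $\mu$ be the stretch factor of $\theta_-$. Fix $m$, and let $n$ be large. Choose good points $x_0,\dots,x_m$ in order along one edge, with consecutive distances between $\mu^{-n}$ and $2\mu^{-n}$. There are points $z_i$ with
\[
d\big(z_i,\kappa(\theta_-^nx_i)\big)\le R_0,\qquad d\big(\theta_+^nz_i,\kappa(x_i)\big)\le R_0 .
\]
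Hence $d(z_i,z_{i+1})$ and $d(\theta_+^nz_i,\theta_+^nz_{i+1})$ are bounded by a constant $R$ independent of $m$ and $n$. With $n_0$ as in Theorem~\ref{age}(2), we obtain
\[
d(\theta_+^{n_0}z_0,\theta_+^{n_0}z_m)\le mR\lambda^{n_0-n}\le1
\]
once $n$ is large. The map $\theta_+^{n_0}$ is a quasi-isometry between trees, so $d(z_0,z_m)$ is bounded independently of $m$. On the other hand, $d(\theta_-^nx_0,\theta_-^nx_m)\ge m$. For large $m$ this is a contradiction.

\medskip
Let $\mathcal G$ be a set of representatives, with $\chi>0$, of the classes in Step 1 that are nonsingular for $\theta_-$. It is infinite. By Lemma~\ref{ends}, every element of $\mathcal G$ is closed for $\psi_-$.

\medskip\noindent\textbf{Step 2.} \emph{Only finitely many elements of $\mathcal G$ are singular for $\psi_-$ or closed for $\psi_+$.}

Let $\psi$ be either of $\psi_\pm$. A closed $\psi$-orbit of $g\in\mathcal G$ is uniformly close to a closed $\theta_-$-orbit, and hence to $G^*$. So there is a $G^*$-invariant, $G^*$-cocompact subforest $\mathcal S$, consisting of one subtree $S_n\subset T_n$ for each $n\in\chi(G^*)$, which contains all points of all these orbits at those levels.

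Different elements of $\mathcal G$ give points of $S_0$ in different $F^*$-orbits. As $S_0$ has finitely many $F^*$-orbits of vertices, only finitely many elements of $\mathcal G$ are singular for $\psi_-$.

Suppose infinitely many are closed for $\psi=\psi_+$. After conjugating by elements of $F^*$, three of them give distinct points $x,y,z$, in this order, on one edge of $S_0$. For $n\ge0$ in $\chi(G^*)$, the geodesic $\psi^n[x,z]$ has its endpoints in $S_n$, so it lies in $S_n$. Let $g$ be the element corresponding to $y$. By Lemma~\ref{ends}(1), a positive power of $g$ has two attracting ends in $\partial S_0=\partial F^*$. By Lemma~\ref{ends}(2), $g$ is closed for $\theta_+$. This contradicts the definition of $\mathcal G$.

\medskip
Any element of $\mathcal G$ not excluded by Step 2 proves the proposition.
\end{proof}

\section{Hyperbolic free-by-cyclic groups}\label{sec:hyp}

Let $G$ be hyperbolic. By Hagen and Wise \cite{HaW}, it acts geometrically on a CAT(0) cube complex $X$. By Agol \cite{Agol}, it is virtually special, so its quasiconvex subgroups are separable \cite{HW}. We use this to find a virtual cohomology class that detects one element and is almost invisible to a prescribed family of paths.

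\begin{lemma}\label{sep}
Let $1\ne g\in G$, and let $A\subset X$ be an axis of $g$. Let $\mathcal P$ be a $G$-invariant family of uniformly quasigeodesic paths in $X$, parametrized by arc length and closed under taking subpaths. Suppose that for each $R$, the members of $\mathcal P$ in the $R$-neighborhood of $A$ have bounded length.

Then there is $m\ge1$ with the following property. For every $\varepsilon>0$ there are a finite index subgroup $G'\ni g^m$, a homomorphism $\eta\colon G'\to\Z$ with $\eta(g^m)=1$, and a locally bounded function $b\colon X\to\Z$, such that $b(ux)=b(x)+\eta(u)$ for $u\in G'$, and $b$ changes by at most $\varepsilon n+1$ along every path of length $n$ in $\mathcal P$.
\end{lemma}

\begin{proof}
Passing to a finite index subgroup of $G$ and a power of $g$, we may assume that no element interchanges the two sides of a hyperplane. Let $W$ be a hyperplane that crosses $A$ transversely at a point $o$, and let $S$ be its stabilizer. Since $W$ is convex, no nontrivial power of $g$ lies in $S$. It follows that coarse overlaps between $A$ and $W$ are bounded. So are those between $A$ and $sA$, uniformly over $s\in S\setminus\{1\}$.

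Put $H=\gen{S,g^m}$. Consider an element
\[
u=s_0g^{mk_1}s_1\cdots g^{mk_r}s_r,\qquad r\ge1,\quad k_i\ne0,\quad s_i\in S,\quad s_1,\dots,s_{r-1}\ne1 .
\]
It determines a broken geodesic from any point of $W$ to any point of $uW$. This path runs alternately in translates of $W$ and along translates of $[o,g^{mk_i}o]$. If $s_0\neq 1$, we may instead start at any point of $A$ and first run along $A$ to $o$. Because overlaps are bounded, for large $m$ all these paths are quasigeodesics with constants independent of $m$. This is the usual ping-pong argument; see \cite{Git}. We can therefore fix $m$ so large that:
\begin{enumerate}[label=(\roman*)]
\item $H$ is quasiconvex;
\item the only $H$-translates of $W$ that meet $A$ are the $g^{mk}W$, $k\in\Z$;
\item no path in $\mathcal P$ meets two distinct $H$-translates of $W$.
\end{enumerate}
For (iii), note that by the Morse lemma such a path would stay in a uniform neighborhood of a translate of $A$ for a length that tends to infinity with $m$.

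Let $R\ge\max\{1/\varepsilon,\,d(o,g^mo)\}$. The elements $u$ with $d(W,uW)\le R$ form finitely many double cosets $SuS$. Since $H$ is separable and contains $S$, some finite index subgroup $G'\ge H$ misses every one of these double cosets that is not contained in $H$. By (iii), a path in $\mathcal P$ of length at most $R$ meets at most one $G'$-translate of $W$.

Let $W^+$ be the closed halfspace of $W$ containing $g^mo$. Define
\[
b(x)=\sum_{uS\in G'/S}\big(1_{uW^+}(x)-1_{uW^+}(o)\big),\qquad \eta(u)=b(uo).
\]
The sum is finite, $\eta$ is a homomorphism, and $b(ux)=b(x)+\eta(u)$. Along a path in $\mathcal P$ of length at most $R$, the function $b$ changes by at most $1$. This gives the required estimate.

Finally, a $G'$-translate of $W$ that meets $[o,g^mo]$ is within distance $R$ of $W$, so it is an $H$-translate. By (ii) it is $W$ or $g^mW$. Hence $\eta(g^m)=1$.
\end{proof}

\begin{theorem}\label{core}
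Let $G$ be hyperbolic, and let $\psi_\pm$ be free flows for $\pm\chi$. There are a finite index subgroup $G'$ and a homomorphism $\xi\colon G'\to\mathbb Q$ such that $\xi$ increases along one of the two flows and $-\xi\notin\Sigma(G')$.
\end{theorem}

\begin{proof}
By Proposition~\ref{asym} and symmetry, we may assume that some $g$ with $\chi(g)>0$ is closed and nonsingular for $\psi_-$ and is not closed for $\psi_+$. Map both forests equivariantly to $X$, and join consecutive points of orbits by geodesics. Let $\mathcal P$ consist of the subpaths of all orbits of $\psi_+$ and of the orbits of vertices of $\psi_-$.

We check the hypothesis of Lemma~\ref{sep}. A neighborhood of an axis of $g$ meets the images of only finitely many $\gen g$-orbits of open edges and vertices. So a sufficiently long orbit segment in this neighborhood visits some cell $e$ and later a translate $g^ke$. For a $\psi_+$-orbit this gives $\psi_+^{k\chi(g)}(e)\supset g^ke$, which makes $g$ closed for $\psi_+$. For a vertex orbit of $\psi_-$ it makes $g$ singular for $\psi_-$. Both are excluded.

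Take $m$ from Lemma~\ref{sep}, and put $s_1=\chi(g^m)$. Since $m$ does not depend on $\varepsilon$, we may choose $\varepsilon$ so small that the $\eta$-height changes by at most $n/(2s_1)$, plus a constant, during $n$ steps of any of the above orbits. Put $\xi_s=\chi-s\eta$. For $0\le s\le s_1$, the homomorphism $\xi_s$ increases along $\psi_+$, and the $(-\xi_s)$-height tends to $+\infty$ along every vertex orbit of $\psi_-$. Moreover $\xi_{s_1}(g^m)=0$. Lemma~\ref{out}, applied to $\psi_-$, $-\chi$ and $-\eta$, gives a rational $s\in(0,s_1]$ with $-\xi_s\notin\Sigma(G')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If the monodromy is fully irreducible, then there are free flows for $\chi$ and $-\chi$. Theorem~\ref{core}, Lemma~\ref{in} and \ref{S1} show that $G$ is virtually a strictly ascending HNN extension of a finitely generated group. In general, the subgroup $G^*$ from the proof of Proposition~\ref{asym} has fully irreducible monodromy. It contains no $\Z^2$, so it is hyperbolic \cite{Bri}, and the first case applies to it.
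\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Both $\omega$ACC and LERF pass to and from finite index subgroups (for $\omega$ACC see \cite[\S7]{BHKLM}), and so does local quasiconvexity. Each of (1) and (2) implies (3). For the remaining implications we may assume $G=F\rtimes\Z$.

Suppose $G$ is not locally quasiconvex. Linton \cite{Lin} proved that a finitely generated mapping torus of a free group is hyperbolic and locally quasiconvex unless it contains the mapping torus of an injective endomorphism of a nontrivial finitely generated free group. If this endomorphism is not onto, then (3) fails at once. If it is onto, then its mapping torus is free-by-cyclic without $\Z^2$ subgroups, hence hyperbolic \cite{Bri}, and (3) fails by Theorem~\ref{thmA}. Thus (3) implies (4).

Assume (4). Then (1) holds by \cite[Theorem B]{BHKLM}. By Feighn and Handel \cite{FH}, $G$ is an HNN extension of a finitely generated free group over a finitely generated subgroup. This splitting is quasiconvex, so $G$ is virtually special \cite{Wise}, and (2) follows from \cite{HW}.
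\end{proof}

\section{Arbitrary free-by-cyclic groups}\label{sec:gen}

\subsection{A trichotomy}

The next proposition collects known consequences of relative train track theory.

\begin{proposition}\label{tri}
Suppose $F$ has rank at least two. After replacing $G$ by some $G(k)$, there is a possibly empty finite family of nontrivial proper free factors $A_i$ of $F$, with normalizers $P_i=A_i\rtimes\Z$ satisfying $\chi(P_i)=\Z$, such that one of the following holds.
\begin{enumerate}
\item[(S)] $G$ splits as a one-edge graph of groups with vertex groups $P_i$. The edge group is generated by an element $t$ with $\chi(t)=1$.
\item[(G)] $G$ splits as a finite bipartite graph of groups. One side is a single vertex carrying a finite-volume hyperbolic $3$-manifold group $M$, and the other side carries the $P_i$. The edge groups are isomorphic to $\Z^2$ and correspond to distinct cusps of $M$.
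\item[(N)] $G$ is hyperbolic relative to the $P_i$. There are flows for $\chi$ and for $-\chi$ whose nontrivial vertex stabilizers are the conjugates of the $A_i$.
\end{enumerate}
Each alternative persists on passing to a further $G(k)$.
\end{proposition}

\begin{proof}
Let $\mathcal A=\{[A_i]\}$ be a maximal proper free factor system that is periodic under the monodromy. Pass to a power fixing each $[A_i]$. If $F=A_1*A_2$ or $F=A_1*\Z$, then the corresponding Bass--Serre tree is invariant. After squaring we obtain (S).

Otherwise, represent a further power by an improved relative train track map that realizes $\mathcal A$ \cite[Theorem 5.1.5]{BFH}. By maximality, the complement of the top stratum represents $\mathcal A$, and the top stratum is exponentially growing. The same holds for the inverse. Collapsing the lower strata in the universal covers gives the two flows described in (N).

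Suppose the top stratum is geometric. Its geometric model \cite[Part I, \S2]{HM2} is obtained by attaching a compact surface to the lower strata along all but one of its boundary curves. The monodromy preserves this decomposition and is pseudo-Anosov on the surface. Taking mapping tori and applying Thurston's hyperbolization theorem gives (G).

Suppose the top stratum is not geometric. Then the nonattracting subgroup system of its lamination is a proper invariant free factor system \cite[Part III, \S1]{HM2}. It carries $\mathcal A$, so it equals $\mathcal A$. Thus every element of $F$ that is loxodromic on $T_0$ has unbounded translation length under iteration of the monodromy. In particular its conjugacy class is not periodic.

Also, no $u\notin F$ normalizes two distinct conjugates $A,B$ of the $A_i$. Otherwise, for nontrivial $a\in A$ and $b\in B$, the elements $u^{-n}abu^n$ would all have the same positive translation length. These two properties are the hypotheses of the theorem of Dahmani and Li \cite{DL}, which says that $G$ is hyperbolic relative to the $P_i$. So (N) holds.
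\end{proof}

\subsection{Filling the free factors}

\begin{proposition}\label{fill}
In case \textup{(N)}, $G$ is virtually a strictly ascending HNN extension of a finitely generated group.
\end{proposition}

\begin{proof}
Choose characteristic finite index subgroups $A_i'\le A_i$, and let $K$ be their normal closure in $F$. It is normal in $G$, and $F/K$ is the free product of a free group and the finite groups $A_i/A_i'$. By residual finiteness, we can choose the $A_i'$ so that $K$ misses any given finite set of nontrivial elements conjugate into the $A_i$. For a sufficiently deep choice, $G/K$ is hyperbolic relative to the virtually cyclic groups $P_i/A_i'$ \cite{Osi}. Hence it is hyperbolic.

Let $\psi$ be either flow. Each $K\backslash T_n$ is a tree, because $K$ is generated by elliptic elements, and $\psi$ descends to the quotient. We claim that for a deep choice, every geodesic $\psi^n(e)$ projects to a geodesic.

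Each turn in $\psi^n(e)$ is an iterated image of a turn in the $\psi$-image of a single edge. There are finitely many $G$-orbits of these initial turns. For each of them, consider the first iterate, if there is one, whose two directions differ by an element $a\in F$. Then $a$ is nontrivial and fixes a vertex. By equivariance, the same $a$ relates the two directions in all later iterates. It therefore suffices that $K$ miss finitely many such elements $a$, which proves the claim.

Choose a $t$-invariant finite index subgroup $F_0\le F$ containing $K$, with $F_0/K$ free. Then $\bar G=(F_0/K)\rtimes\gen t$ is a hyperbolic free-by-cyclic group, and our two flows descend to free flows of $\bar G$. Theorem~\ref{core} provides a finite index subgroup $\bar G'\le\bar G$ and a homomorphism $\xi$.

Let $G'\le G$ be the preimage of $\bar G'$, and let $\xi'$ be the pullback of $\xi$. The vertex stabilizers in $G'$ lie in $K$, so $\xi'$ vanishes on them. A height function for $\xi$ pulls back to one for $\xi'$, so $\xi'$ increases along one of the original flows. Hence $\xi'\in\Sigma(G')$ by Lemma~\ref{in}, while $-\xi'\notin\Sigma(G')$ by \ref{S2}. Now apply \ref{S1}.
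\end{proof}

\subsection{Ascending chains}

The splitting in case (S) need not be acylindrical. We will replace it by an acylindrical hierarchy.

\begin{lemma}\label{roots}
If the monodromy acts trivially on $H_1(F;\Z/3)$, then $G$ has unique roots.
\end{lemma}

\begin{proof}
An automorphism of a free group that is trivial on $\Z/3$-homology fixes every periodic conjugacy class \cite[Part II, Theorem 4.1]{HM2}. Let $x\in G$. Extend conjugation by $x$ to $F*\gen z$ by fixing $z$, and consider the class of $az$ for $a\in F$. We find that if $a$ commutes with a nonzero power of $x$, then it commutes with $x$. If $x^n=y^n$ with $n\ge1$, then $a=x^{-1}y$ lies in $F$ and commutes with $x^n$. So it commutes with $x$, whence $a^n=1$ and $a=1$.
\end{proof}

\begin{lemma}\label{acyl}
Suppose $G$ has unique roots. Let $L\le G$ split as a one-edge graph of groups with vertex groups in $\HH_d$ and edge group $\gen t$, where $\chi(t)=1$. Then $L\in\HH$.
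\end{lemma}

\begin{proof}
We argue by induction on $d$. Every edge stabilizer in the Bass--Serre tree has a generator with $\chi=1$. By uniqueness of roots, two edge stabilizers are equal or intersect trivially.

Suppose the splitting is an HNN extension of a group $V$ in which the two images of $t$ are conjugate. Then $L=V*_{\gen t}\Z^2$, and we use this splitting instead.

Let $e=[v,w]$ be an edge with stabilizer $\gen t$, and let $C_v,C_w$ be the centralizers of $t$ in $L_v,L_w$. The edges at $v$ that are fixed by $t$ now form a single $C_v$-orbit, and similarly at $w$. If $C_v$ or $C_w$ equals $\gen t$, then no path of length three has nontrivial stabilizer, and $L\in\HH_{d+1}$. So we may assume that both $C_v=(C_v\cap F)\times\gen t$ and $C_w=(C_w\cap F)\times\gen t$ contain $\Z^2$.

\smallskip\noindent\textbf{Case 1: $d\ge1$.}
The groups $L_v,L_w$ act $k$-acylindrically, for some $k$, on trees with abelian edge stabilizers and vertex stabilizers in $\HH_{d-1}$. In these trees $t$ is elliptic, because its centralizer is not cyclic. Its fixed set is bounded, so $C_v$ and $C_w$ each fix a vertex. Blow up $v$ and $w$ equivariantly to these trees, attaching $e$ at those fixed vertices.

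In the resulting tree, the translates of $e$ with a given stabilizer form a connected subtree. Thus a path with nontrivial stabilizer contains at most $2k$ edges that are not translates of $e$. Collapsing the orbit of $e$ gives an acylindrical splitting of $L$ over abelian groups. All its vertex groups but one lie in $\HH_{d-1}$, and the remaining one lies in $\HH$ by induction. So $L\in\HH$.

\smallskip\noindent\textbf{Case 2: $d=0$.}
Since $L_v$ is a piece, $C_v$ is either isomorphic to $\Z^2$ or equal to $L_v$. The same holds at $w$. The centralizer of $t$ in $L$ is
\[
Z=C_v*_{\gen t}C_w=\big((C_v\cap F)*(C_w\cap F)\big)\times\gen t ,
\]
which is a piece. Subdivide the edge of the graph of groups, giving the new vertex the group $Z$ and the two new edges the groups $C_v$ and $C_w$.

In the new tree, the stabilizers of two distinct edges at the vertex of $Z$ intersect in $\gen t$. Distinct translates of this vertex correspond to distinct conjugates of $t$. So a path with two such vertices in its interior has trivial stabilizer, and the splitting is acylindrical.

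If $C_v$ is not abelian, then $C_v=L_v$, and we collapse the corresponding edge. We do the same for $C_w$. In the HNN case at most one of the two edges is collapsed: otherwise both images of $t$ would generate the center of the vertex group, so they would coincide. The result is an acylindrical splitting over abelian groups whose vertex groups are pieces.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
That (1) implies (2) was noted in the introduction.

Assume (3). Pieces are compact $3$-manifold groups, so they satisfy $\omega$ACC \cite[Theorem A]{BHKLM}. By \cite[Theorem C]{BHKLM}, a coherent torsion-free group satisfies $\omega$ACC if it is the fundamental group of a finite acylindrical graph of groups with finitely generated abelian edge groups and $\omega$ACC vertex groups. Now $G$ is torsion-free and coherent \cite{FH}, and its abelian subgroups are finitely generated. By induction on $d$, every subgroup of $G$ in $\HH_d$ satisfies $\omega$ACC. This gives (1).

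Assume (2). We show by induction on the rank of $F$ that some $G(k)$ lies in $\HH$. This is clear in rank one. In higher rank we apply Proposition~\ref{tri}. The class $\HH$ is closed under passing to finite index subgroups. So, after passing to a further $G(k)$, we may assume by induction that every $P_i$ lies in $\HH$, and by Lemma~\ref{roots} that $G$ has unique roots.

Case (N) is excluded by Proposition~\ref{fill}. In case (S), Lemma~\ref{acyl} gives $G\in\HH$. In case (G), distinct cusp subgroups of $M$ intersect trivially, and every path of length three in the Bass--Serre tree has a translate of the vertex of $M$ in its interior. So the splitting is acylindrical, and again $G\in\HH$.
\end{proof}

\subsection{Subgroup separability}

We use two known obstructions. Kudlinska \cite{Kud} proved that if $G$ is LERF and its monodromy grows polynomially, then the monodromy has finite order. Sun \cite{Sun} proved that an amalgam of two finite-volume hyperbolic $3$-manifold groups, along a nontrivial geometrically finite subgroup of infinite index in both, is not LERF. This applies to amalgams along nontrivial abelian subgroups. Orientability plays no role here, since separability in the factors lets us pass to orientable covers that meet the edge group in the same finite index subgroup.

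\begin{proof}[Proof of Theorem~\ref{thmC}]
Pieces are LERF \cite{Sco,Agol,Wise}, and LERF passes to finite index overgroups.

Conversely, let $G$ be LERF. We show by induction on the rank of $F$ that some $G(k)$ is a piece. Rank one is clear. In higher rank we apply Proposition~\ref{tri}, and we may assume that every $P_i$ is a piece. Case (N) is excluded by Proposition~\ref{fill}.

Suppose that (S) holds and all the $P_i$ are products. Then a power of the monodromy is inner on each $A_i$, so the monodromy grows at most linearly. By Kudlinska's theorem it has finite order, and we are done.

In the remaining cases, the Bass--Serre tree has an edge $e=[v,w]$ such that $G_v$ is a hyperbolic $3$-manifold group, unless $G=M$ already. In case (G), if all neighbors of the vertex of $M$ have valence one, then again $G=M$. So we may assume that $w$ has valence at least two, and we derive a contradiction.

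If $G_w$ is a hyperbolic $3$-manifold group, then $G_v*_{G_e}G_w\le G$ contradicts Sun's theorem. So $G_w=F'\times\gen z$ with $F'\ne1$, and every neighbor of $w$ is a translate of $v$. We choose a second edge $e'=[w,v']$ and finite index subgroups $C\le G_e$ and $C'\le G_{e'}$ as follows.

In case (S), the centralizer of $G_e$ in $G_w$ is not cyclic. Translating $e$ by an element of this centralizer outside $G_e$ gives $e'\neq e$ with $G_{e'}=G_e$. Put $C=C'=G_e$.

In case (G), take any $e'\ne e$ at $w$. If $G_e$ and $G_{e'}$ are commensurable, let $C=C'$ be their intersection. Otherwise they have finite index subgroups $C=\gen{c,z^k}$ and $C'=\gen{c',z^k}$, where $c,c'\in F'$ generate a free group of rank two.

In each case $B=\gen{C,C'}$ equals $C*_DC'$, where $D=C\cap C'\ne1$. The edges $e$ and $e'$ lie in different $B$-orbits, and their stabilizers in $B$ are $C$ and $C'$. By separability, there are finite index subgroups $M_1\le G_v$ and $M_2\le G_{v'}$ with $M_1\cap G_e=C$ and $M_2\cap G_{e'}=C'$. Bass--Serre theory now gives
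\[
\gen{M_1,M_2}=M_1*_CB*_{C'}M_2=M_1*_DM_2 .
\]
This subgroup of $G$ is not LERF by Sun's theorem, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{BHKLM} E. A. Bering IV, J. Heikamp, J. Kohav, N. Lazarovich and Z. Munro, \emph{Ascending chains in 3-manifold and (relatively) hyperbolic groups}, arXiv:2603.27447.

\bibitem{BL} E. A. Bering IV and N. Lazarovich, \emph{Ascending chains of free subgroups in closed hyperbolic and graph 3-manifold groups}, arXiv:2111.11777.

\bibitem{BF} M. Bestvina and M. Feighn, \emph{Outer limits}, preprint, 1994.

\bibitem{BFH} M. Bestvina, M. Feighn and M. Handel, \emph{The Tits alternative for $\mathrm{Out}(F_n)$ I}, Ann. of Math. 151 (2000).

\bibitem{BH} M. Bestvina and M. Handel, \emph{Train tracks and automorphisms of free groups}, Ann. of Math. 135 (1992).

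\bibitem{BNS} R. Bieri, W. D. Neumann and R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987).

\bibitem{Bri} P. Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. 10 (2000).

\bibitem{BKS} R. G. Burns, A. Karrass and D. Solitar, \emph{A note on groups with separable finitely generated subgroups}, Bull. Austral. Math. Soc. 36 (1987).

\bibitem{DL} F. Dahmani and R. Li, \emph{Relative hyperbolicity for automorphisms of free products and free groups}, J. Topol. Anal. 14 (2022).

\bibitem{DKL} S. Dowdall, I. Kapovich and C. J. Leininger, \emph{McMullen polynomials and Lipschitz flows for free-by-cyclic groups}, J. Eur. Math. Soc. 19 (2017).

\bibitem{FH} M. Feighn and M. Handel, \emph{Mapping tori of free group automorphisms are coherent}, Ann. of Math. 149 (1999).

\bibitem{Fri} D. Fried, \emph{The geometry of cross sections to flows}, Topology 21 (1982).

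\bibitem{Git} R. Gitik, \emph{Ping-pong on negatively curved groups}, J. Algebra 217 (1999).

\bibitem{Gui} V. Guirardel, \emph{C\oe ur et nombre d'intersection pour les actions de groupes sur les arbres}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005).

\bibitem{HaW} M. F. Hagen and D. T. Wise, \emph{Cubulating hyperbolic free-by-cyclic groups: the general case}, Geom. Funct. Anal. 25 (2015).

\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{HM1} M. Handel and L. Mosher, \emph{Parageometric outer automorphisms of free groups}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{HM2} M. Handel and L. Mosher, \emph{Subgroup decomposition in $\mathrm{Out}(F_n)$}, Mem. Amer. Math. Soc. 264 (2020).

\bibitem{Hig} G. Higman, \emph{Almost free groups}, Proc. London Math. Soc. (3) 1 (1951).

\bibitem{KL} D. Kielak and M. Linton, \emph{Virtually free-by-cyclic groups}, Geom. Funct. Anal. 34 (2024).

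\bibitem{KoL} J. Kohav and N. Lazarovich, \emph{Ascending chains of free quasiconvex subgroups}, arXiv:2405.13534.

\bibitem{Kud} M. Kudlinska, \emph{On subgroup separability of free-by-cyclic and deficiency 1 groups}, Bull. Lond. Math. Soc. 56 (2024).

\bibitem{LNW} I. J. Leary, G. A. Niblo and D. T. Wise, \emph{Some free-by-cyclic groups}, in Groups St Andrews 1997 in Bath, II, Cambridge Univ. Press, 1999.

\bibitem{Lin} M. Linton, \emph{The geometry of subgroups of mapping tori of free groups}, preprint, 2025.

\bibitem{Liu} Y. Liu, \emph{Virtual homological spectral radius of surface automorphisms}, J. Amer. Math. Soc. 33 (2020).

\bibitem{OAI} OpenAI, \emph{Virtual compact specialness of hyperbolic one-relator groups}, preprint, github.com/openai/math, 2026.

\bibitem{Osi} D. V. Osin, \emph{Peripheral fillings of relatively hyperbolic groups}, Invent. Math. 167 (2007).

\bibitem{Sco} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

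\bibitem{Shu} M. Shusterman, \emph{Ascending chains of finitely generated subgroups}, J. Algebra 471 (2017).

\bibitem{Str} R. Strebel, \emph{Notes on the Sigma invariants}, arXiv:1204.0214.

\bibitem{Sun} H. Sun, \emph{Geometrically finite amalgamations of hyperbolic 3-manifold groups are not LERF}, Proc. Lond. Math. Soc. 118 (2019).

\bibitem{Tak} M. Takahasi, \emph{Note on chain conditions in free groups}, Osaka Math. J. 3 (1951).

\bibitem{Wise} D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton Univ. Press, 2021.

\end{thebibliography}

\end{document}
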